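# Stable solutions are universally $C^{1,\alpha}$ up to dimension six, and the MEMS regularity problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be nonnegative and nondecreasing. We prove that stable solutions of $-\Delta u=f(u)$ satisfy a $C^{1,\alpha}$ estimate independent of $f$ in dimensions $n\le6$, both in the interior and up to the boundary. No such gradient estimate holds for $n\ge7$. Consequently, the extremal solution of the MEMS problem is regular for $n\le 6$ for every positive, nondecreasing, nonintegrable nonlinearity. This answers an open problem of Bruera and Cabré. We also remove the convexity assumption on $f$ from the boundary Hölder estimate in $C^3$ domains for $n\le9$.

## 1. Introduction

A solution $u\in C^2(U)$ of $-\Delta u=f(u)$ in an open set $U\subset\mathbb R^n$ is *stable* if
$$\int_U f'(u)\psi^2\le\int_U|\nabla\psi|^2\qquad\text{for all }\psi\in C_c^1(U).$$
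We call $u$ *admissible* if it is a stable $C^2$ solution for some nonnegative, nondecreasing $C^1$ function $f$, defined on an interval containing $u(U)$. This class is invariant under $u\mapsto a\,u(x_0+s\,\cdot)+b$ for $a,s>0$.

In the MEMS problem, $f$ is defined on $[0,1)$ and $F(t)=\int_0^tf$ tends to $\infty$ as $t\uparrow1$. A solution is *regular* if $u<1$. For $n\ge7$, the function $1-|x|$ is a singular stable solution, with $f(t)=(n-1)/(1-t)$.

### Previous results

Bruera and Cabré [1] proved regularity for $n\le6$ under the Crandall–Rabinowitz type condition
$$\liminf_{t\uparrow1}\ f(t)f''(t)/f'(t)^2>1.\tag{CR}$$
Their paper also reviews earlier results for special classes of $f$, due to Mignot–Puel, Castorina–Esposito–Sciunzi and Luo–Ye–Zhou. Without (CR), they obtained global regularity for convex $f$ when $n\le2$. They asked:

> *Does regularity of stable solutions hold up to the optimal dimension for singular nonlinearities under no Crandall–Rabinowitz type condition?*

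Peng and Villegas [8] answered this for radial solutions and left the nonradial case open. Figalli and Franceschini [6] proved a universal $C^{1,1}$ estimate for convex $f$ when $n=2$. In higher dimensions they bounded the dimension of the singular set in terms of $f$, under further conditions on $f$.

For nonradial solutions and $3\le n\le9$, the known regularity uniform in $f$ is $C^{\alpha_0}$ for some small $\alpha_0>0$. This is due to Cabré, Figalli, Ros-Oton and Serra [3] for $f\ge0$, and to Huang, Zhou and Zou [7] for sign-changing $f$. The boundary Hölder estimates of [3] and of Erneta [5] require $f$ to be nonnegative, nondecreasing and convex.

### New results

**Theorem 1.** *There are absolute constants $\alpha\in(0,\frac12]$ and $C$ such that, if $n\le6$ and $u$ is admissible in $B_1\subset\mathbb R^n$, then*
$$\|u\|_{C^{1,\alpha}(\overline B_{1/2})}\le C\|u\|_{L^1(B_1)},\qquad [F(u)]_{C^\alpha(\overline B_{1/2})}\le C\|u\|_{L^1(B_1)}^2,\tag{1.1}$$
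*where $F'=f$. If moreover $u\ge0$, $f$ is defined at $0$, and $F(0)=0$, then*
$$\|F(u)\|_{L^\infty(B_{1/2})}\le C\|u\|^2_{L^1(B_1)}.\tag{1.2}$$

Estimate (1.2) is the main estimate of [1], now without (CR) and with a constant independent of $f$. For $n\ge7$, even a Lipschitz version of (1.1) fails (Section 7).

**Theorem 2.** *Let $f\in C^1(\mathbb R)$ be nonnegative and nondecreasing, and let $F(t)=\int_0^tf$. Let $\Omega\subset\mathbb R^n$ be a bounded $C^3$ domain; if $f$ is convex, $C^{1,1}$ suffices. Let $u\in C^2(\Omega)\cap C(\overline\Omega)$ be a stable solution with $u=0$ on $\partial\Omega$. Then, with $\gamma>0$ and $C$ depending only on $\Omega$:*

*(i) if $n\le9$, then $\|u\|_{C^\gamma(\overline\Omega)}\le C\|u\|_{L^1(\Omega)}$;*

*(ii) if $n\le6$, then $\|u\|_{C^{1,\alpha}(\overline\Omega)}\le C\|u\|_{L^1(\Omega)}$ and $F(\max u)\le C\|u\|_{L^1(\Omega)}^2$.*

Part (i) is new only for nonconvex $f$.

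Now let $f\in C^1([0,1))$ be nondecreasing with $f(0)>0$, and consider
$$-\Delta u=\lambda f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega.$$
Let $\lambda^*\in(0,\infty)$ be the supremum of those $\lambda$ for which there is a classical solution with $\max u<1$. It is standard that for $0<\lambda<\lambda^*$ there is a minimal solution $u_\lambda$, which is stable and increasing in $\lambda$. The *extremal solution* is $u^*=\lim_{\lambda\uparrow\lambda^*}u_\lambda$.

**Corollary 3.** *Let $n\le6$, and assume in addition that $\int_0^1f=\infty$.*

*(a) If $\Omega$ is as in Theorem 2, then $\lambda^*F(\max u^*)\le C(\Omega)$. In particular, $\max u^*<1$ and $u^*$ is a classical solution.*

*(b) Let $0\le u\le1$ be a distributional solution of $-\Delta u=f(u)$ in an open set, which is locally an $L^1$ limit of admissible functions. Then $u<1$ everywhere.*

### Method

We start from a device of Cabré [2], which is the key step in Erneta's work [5, Section 3]. One differentiates the equation along dilations and pairs the result with a second test function. The term containing $f'(u)$ is then estimated by Cauchy–Schwarz and stability.

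We change this in two ways. First, we apply stability to only one of the two factors, compute the other from the equation, and optimize over the test function. This gives a nonlocal quadratic inequality for $u$ in which $f$ does not appear. Second, we use the conformal vector fields of the sphere together with dilations. In $\mathbb R^6$, a suitable combination of the resulting quadratic forms is nonnegative at the Lipschitz scaling.

Besides standard linear theory, we use three published results.

* **[3, Theorem 1.2].** If $u$ is admissible in $B_1$, then $\|\nabla u\|_{L^2(B_{1/2})}\le C(n)\|u\|_{L^1(B_1)}$. If $n\le9$, then for some $\alpha_0(n)>0$,
$$\|u\|_{C^{\alpha_0}(\overline B_{1/2})}\le C(n)\|u\|_{L^1(B_1)}.\tag{1.3}$$
* **[4], restated in [5, Theorem 1.4].** Let $\mathcal L=a_{ij}\partial_{ij}+b_i\partial_i$ be uniformly elliptic, with $a_{ij}$ Lipschitz and $b_i$ continuous on $\overline{B_1^+}$. Let $f\in C^1(\mathbb R)$ be nonnegative and nondecreasing. Let $0\le u\in W^{3,q}(B_1^+)$, $q>n$, solve $-\mathcal Lu=f(u)$ and vanish on the flat boundary. If $-\mathcal L-f'(u)$ has a positive supersolution, then $\|\nabla u\|_{L^2(B_{1/2}^+)}\le C(\mathcal L)\|u\|_{L^1(B_1^+)}$.
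* **[5, Theorem 1.1].** Theorem 2(i) holds when $f$ is convex and $\Omega$ is $C^{1,1}$.

We write $r=|x|$ and $\theta=x/r$, and denote by $\bar w(r)$ the mean of $w$ over $\partial B_r$. Repeated indices are summed.

## 2. A quadratic form

For a vector field $Z$ in $\mathbb R^n$, set
$$L_Zw:=\Delta(Z\cdot\nabla w)-Z\cdot\nabla\Delta w=2\partial_iZ_j\,w_{ij}+\Delta Z\cdot\nabla w .$$
In divergence form,
$$L_Zw=2\partial_i(\partial_iZ_j\,w_j)-\Delta Z\cdot\nabla w.\tag{2.1}$$
Suppose that $Z$ or $w$ has compact support. Using $2w_kw_{ij}=\partial_i(w_jw_k)+\partial_j(w_iw_k)-\partial_k(w_iw_j)$ and integrating by parts, we get
$$\int(Z\cdot\nabla w)L_Zw=\int q_Z(\nabla w),\tag{2.2}$$
where
$$q_Z(\xi)=-\partial_iZ_j\,\partial_iZ_k\,\xi_j\xi_k-\partial_iZ_j\,\partial_jZ_k\,\xi_i\xi_k-(Z\cdot\xi)(\xi\cdot\nabla\operatorname{div}Z)+\partial_k(Z_k\partial_iZ_j)\,\xi_i\xi_j .$$
In particular,
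$$|q_Z(\xi)|\le C\big(|\nabla Z|^2+|Z||\nabla^2Z|\big)|\xi|^2.$$
Identity (2.2) also holds over a domain $\Omega$ if $Z$ is tangent to $\partial\Omega$ and $w=0$ there. Indeed, each boundary term contains a factor $Z\cdot\nabla w$ or $Z\cdot\nu$, where $\nu$ is the unit normal.

**From here to the end of Section 4, $n=6$.** Let
$$\|h\|_{-1}=\sup\Big\{\int h\psi:\ \psi\in C_c^\infty(\mathbb R^6),\ \|\nabla\psi\|_{L^2}\le1\Big\}.$$
This norm comes from the inner product $\langle h,k\rangle_{-1}=\int h\,(-\Delta)^{-1}k$. By Hardy's inequality,
$$\|\operatorname{div}\mathbf a+b\|_{-1}\le\|\mathbf a\|_{L^2}+\tfrac12\|rb\|_{L^2}.\tag{2.3}$$

Let $Z$ be smooth in $\mathbb R^6\setminus\{0\}$, and let $w\in C^2$ with $\Delta w\in C^1$. Assume that $Z$ or $w$ is compactly supported in $\mathbb R^6\setminus\{0\}$. Define
$$\mathcal B_Z(w)=\|Z\cdot\nabla\Delta w\|_{-1}^2+\int(Z\cdot\nabla w)(Z\cdot\nabla\Delta w).\tag{2.4}$$
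Put $\zeta=Z\cdot\nabla w$, substitute $Z\cdot\nabla\Delta w=\Delta\zeta-L_Zw$, and expand. The terms $\int|\nabla\zeta|^2$ cancel, and (2.2) gives
$$\mathcal B_Z(w)=\|L_Zw\|_{-1}^2+\int q_Z(\nabla w).\tag{2.5}$$
By (2.1) and (2.3), $\mathcal B_Z$ is therefore $H^1$-continuous on functions supported in a fixed compact subset of $\mathbb R^6\setminus\{0\}$.

## 3. Positivity in dimension six

We use the following vector fields and weights:
$$X_0=r^{-2}\theta,\quad\kappa_0=1;\qquad X_a=r^{-2}(e_a-\theta_a\theta),\quad\kappa_a=\tfrac13\quad(1\le a\le6).$$

**Proposition 4.** *If $w\in C_c^2(\mathbb R^6\setminus\{0\})$ and $\Delta w\in C^1$, then*
$$\sum_{a=0}^6\kappa_a\mathcal B_{X_a}(w)\ \ge\ \frac54\,|S^5|\int_0^\infty\bar w'(r)^2\,\frac{dr}r .$$

*Proof.* By density we may assume that $w$ is smooth.

**Step 1: diagonalization.** Write $r=e^t$ and $w=rW(t,\theta)$. Then $\Delta w=r^{-1}G$, where $G=\big((\partial_t+3)^2-4+\Delta_S\big)W$. Here $\Delta_S$ and $\nabla_S$ are the Laplacian and the $\mathbb R^6$-valued gradient on $S^5$. For $1\le a\le 6$,
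$$\begin{aligned}X_0\cdot\nabla w&=r^{-2}(\partial_t+1)W,& X_0\cdot\nabla\Delta w&=r^{-4}(\partial_t-1)G,\\ X_a\cdot\nabla w&=r^{-2}(\nabla_SW)_a,& X_a\cdot\nabla\Delta w&=r^{-4}(\nabla_SG)_a .\end{aligned}$$
We have $dx=r^6\,dt\,d\theta$ and
$$\int|\nabla(r^{-2}\Psi)|^2dx=\iint\big(\Psi_t^2+|\nabla_S\Psi|^2+4\Psi^2\big)\,dt\,d\theta .$$
By duality,
$$\|r^{-4}H\|_{-1}^2=\iint H\,(-\partial_t^2-\Delta_S+4)^{-1}H\;dt\,d\theta.\tag{3.1}$$

Expand $W=\sum_YW_Y(t)Y(\theta)$ in a real orthonormal basis of spherical harmonics. Take the unitary Fourier transform in $t$, so that $\partial_t$ becomes $i\tau$. For $Y$ of degree $\ell$, put
$$\mu=\ell+2,\qquad M=\mu^2,\qquad T=\tau^2,\qquad D=M+T,\qquad m=D-9-6i\tau .$$
Then $-\Delta_SY=(M-4)Y$ and $\widehat G_Y=-m\widehat W_Y$. The inverse operator in (3.1) acts as multiplication by $1/D$. Hence $\mathcal B_{X_0}(w)=\sum_Y\int\sigma_0|\widehat W_Y|^2d\tau$, where
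$$\sigma_0=\frac{(1+T)|m|^2}{D}+\operatorname{Re}\big[(1-i\tau)^2m\big].$$
Here $|m|^2=(D-9)^2+36T$, and the real part equals $(D-9)(1-T)-12T$. Therefore
$$\sigma_0=\frac RD,\qquad R=(M-9)(2M-9)+(90-17M)T+17T^2.\tag{3.2}$$

For the tangential fields, write $\nabla_SY=Y^-+Y^+$, where
$$Y^-=\frac{\mu+2}{2\mu}\big(\nabla_SY+\ell\,\theta Y\big),\qquad Y^+=\frac{\mu-2}{2\mu}\big(\nabla_SY-(\ell+4)\theta Y\big).$$
The expressions in parentheses are the restrictions to $S^5$ of the gradients of the harmonic functions $r^\ell Y$ and $r^{-\ell-4}Y$. So the components of $Y^\pm$ are spherical harmonics of degree $\ell\pm1$. Also,
$$\|Y^\pm\|^2_{L^2(S^5)}=(M-4)\,\frac{\mu\mp2}{2\mu}.$$
For distinct basis elements $Y,Y'$ and any constants $c,c'$,
$$\int_{S^5}(\nabla_SY+c\,\theta Y)\cdot(\nabla_SY'+c'\theta Y')=0,$$
so no cross terms remain after summing over $a$. Thus $\sum_{a=1}^6\mathcal B_{X_a}(w)=\sum_Y\int\sigma_1|\widehat W_Y|^2d\tau$, where
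$$\sigma_1=(M-4)\left[\frac{|m|^2}{2\mu}\left(\frac{\mu+2}{(\mu-1)^2+T}+\frac{\mu-2}{(\mu+1)^2+T}\right)-(D-9)\right].$$
The product of the two inner denominators is
$$E=(M-1)^2+2(M+1)T+T^2,$$
and the square bracket equals $|m|^2(D+5)/E-(D-9)$. Expanding gives
$$\sigma_1=\frac{(M-4)S}{E},\qquad S=-2(M-9)(M+23)+(28M+188)T+30T^2.\tag{3.3}$$

**Step 2: the radial mode.** For $\ell=0$ we have $M=4$, so $\sigma_1=0$ and
$$\sigma_0=(1+T)\,\frac{5+17T}{4+T}\ge\frac54(1+T).$$
Since $\bar w'=(1+\partial_t)\overline W$, this mode contributes at least the right-hand side of the proposition.

**Step 3: the other modes.** It remains to show that $\sigma_0+\frac13\sigma_1\ge0$ for $M=9,16,25,\dots$ and $T\ge0$. By (3.2) and (3.3),
$$3DE\big(\sigma_0+\tfrac13\sigma_1\big)=3RE+(M-4)DS=c_0+c_1T+c_2T^2+c_3T^3+51T^4,$$
where
$$\begin{aligned}c_0&=(M-9)(4M^3-77M^2+244M-27),\\ c_1&=-13M^3+278M^2-493M-900,\\ c_2&=13M^2+211M+82,\\ c_3&=81M+252.\end{aligned}$$
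For $M=9$ we have $(c_0,c_1)=(0,7704)$, and for $M=16$ we have $(c_0,c_1)=(3843,9132)$. In both cases all coefficients are nonnegative.

For $M\ge25$, put $K=M-19$. Since $39M\ge751$,
$$c_0\ge M^2(M-9)(4M-77)\ge4M^2K^2.$$
Since $31M^2\ge493M+900$, we have $c_1\ge-13M^2K$. Finally, $c_2\ge13M^2$. Hence
$$c_0+c_1T+c_2T^2\ge M^2\big(4K^2-13KT+13T^2\big)\ge0,$$
because $13^2<4\cdot4\cdot13$. ∎

## 4. The key estimate

**Proposition 5.** *Let $u$ be admissible in $B_2\subset\mathbb R^6$, with $|u|\le1$ and $|\nabla u(0)|\le1$. Then, for an absolute constant $C$,*
$$\int_0^{1/2}\bar u'(r)^2\,\frac{dr}r\le C .$$

*Proof.* Put $p=\nabla u(0)$ and $v=u-u(0)-p\cdot x$. Then $v$ is superharmonic and $|v|\le4$. Testing with a cutoff, and applying Caccioppoli's inequality to the nonnegative subharmonic function $4-v$, we get
$$\int_{B_s}\big(|\Delta v|+|\nabla v|^2\big)\le Cs^4\qquad(0<s\le1).$$
Summing over dyadic annuli gives
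$$\int_{B_1}\big(|\nabla v|^2+r^{-3}|\Delta v|+r^{-4}|\nabla v|+r^{-5}|v|\big)\le C.\tag{4.1}$$
Since $u\in C^2$, we also have $|v|+r|\nabla v|\le C_ur^2$ in $B_1$. Constants denoted $C_u$ may depend on $u$. They will disappear in the limit $\varepsilon\to0$ below.

For small $\varepsilon>0$, choose a cutoff $\chi\in C_c^\infty(\{\varepsilon<r<1\})$ with $\chi=1$ on $\{2\varepsilon\le r\le\frac12\}$ and $|\nabla^k\chi|\le Cr^{-k}$ for $k\le3$. Its derivatives vanish outside the annuli
$$A_{\rm in}=\{\varepsilon<r<2\varepsilon\},\qquad A_{\rm out}=\{\tfrac12<r<1\}.$$

**Step 1: stability gives $\mathcal B_{\chi X_a}(u)\le C$.** Let $Z=\chi X_a$, $\zeta=Z\cdot\nabla u$ and $h=Z\cdot\nabla\Delta u$. Differentiating the equation along $Z$ gives $h=-f'(u)\zeta$. Since $f'\ge0$ and $u$ is stable, every $\psi\in C_c^\infty(B_2)$ satisfies
$$\Big(\int h\psi\Big)^2\le\int f'(u)\zeta^2\int f'(u)\psi^2\le\Big(-\int\zeta h\Big)\int|\nabla\psi|^2 .$$
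Taking the supremum over $\psi$, we obtain
$$\iint\mathcal G(x,y)h(x)h(y)\,dx\,dy+\int\zeta h\le0,$$
where $\mathcal G$ is the Dirichlet Green function of $B_2$.

The Newtonian kernel equals $\mathcal G+\mathcal H$, with $\mathcal H$ smooth in $B_2\times B_2$. Integrate by parts once in each variable, and use $|Z|+|\nabla Z|\le Cr^{-3}$ and (4.1). This gives
$$\mathcal B_Z(u)\le\iint\mathcal H(x,y)h(x)h(y)\,dx\,dy\le C\Big(\int_{B_1}r^{-3}|\Delta u|\Big)^2\le C .$$

**Step 2: removing the affine part.** By (2.4),
$$\sum_a\kappa_a\big[\mathcal B_{\chi X_a}(u)-\mathcal B_{\chi X_a}(v)\big]=\int\chi^2P\cdot\nabla\Delta v=-\int v\,\Delta\operatorname{div}(\chi^2P),$$
where
$$P=\sum_a\kappa_a(X_a\cdot p)X_a=r^{-4}\Big[(\theta\cdot p)\theta+\tfrac13\big(p-(\theta\cdot p)\theta\big)\Big].$$
We have $\operatorname{div}P=-\frac23r^{-6}\,p\cdot x$, which is harmonic in $\mathbb R^6\setminus\{0\}$. So $\Delta\operatorname{div}(\chi^2P)$ vanishes outside $A_{\rm in}\cup A_{\rm out}$, and it is $O(r^{-7})$ there. Together with Step 1, this yields
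$$\sum_a\kappa_a\mathcal B_{\chi X_a}(v)\le C+C_u\varepsilon.\tag{4.2}$$

**Step 3: moving the cutoff.** Let $w=\chi v$ and $X=X_a$. We claim that
$$\mathcal B_X(w)\le\mathcal B_{\chi X}(v)+C+C_u\varepsilon.\tag{4.3}$$
We compare the two sides using (2.5). Put $g=|\nabla v|+|v|/r$. Then $|\nabla w|\le Cg$, and
$$\int_{A_{\rm out}}r^{-6}g^2\le C,\qquad\int_{A_{\rm in}}r^{-6}g^2\le C_u\varepsilon^2,\qquad\int_{B_1}r^{-6}g^2\le C_u.\tag{4.4}$$
The functions $q_X(\nabla w)$ and $q_{\chi X}(\nabla v)$ agree outside the two annuli, and they are $O(r^{-6}g^2)$ on them. So their integrals differ by at most $C+C_u\varepsilon^2$.

By (2.1),
$$L_Xw-L_{\chi X}v=e_{\rm in}+e_{\rm out}.$$
Each term on the right has the form $\operatorname{div}\mathbf a+b$, where $\mathbf a$ and $b$ vanish outside the corresponding annulus and $|\mathbf a|+r|b|\le Cr^{-3}g$. By (2.3) and (4.4),
$$\|e_{\rm out}\|_{-1}\le C,\qquad\|e_{\rm in}\|_{-1}\le C_u\varepsilon,\qquad\|L_Xw\|_{-1}\le C_u .$$
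Expanding the square, we get
$$\|L_Xw\|_{-1}^2\le\|L_{\chi X}v\|^2_{-1}+2|\langle L_Xw,e_{\rm out}\rangle_{-1}|+C_u\varepsilon .$$

Let $\phi=(-\Delta)^{-1}e_{\rm out}$. Then $\|\nabla\phi\|_{L^2}+\|\phi/r\|_{L^2}\le C$. Since $\phi$ is harmonic in $B_{1/2}$, we also have $|\phi|+|\nabla\phi|\le C$ in $B_{1/4}$. By (2.1),
$$|\langle L_Xw,e_{\rm out}\rangle_{-1}|=\Big|\int\phi\,L_Xw\Big|\le C\int_{B_1}\big(r^{-3}|\nabla\phi|+r^{-4}|\phi|\big)g\le C.$$
The last bound follows from (4.1), using the pointwise bound on $\phi$ in $B_{1/4}$ and Cauchy–Schwarz in $B_1\setminus B_{1/4}$. This proves (4.3).

**Conclusion.** We have $\bar w'=\bar u'$ on $(2\varepsilon,\frac12)$. Proposition 4, (4.3) and (4.2) give
$$\int_{2\varepsilon}^{1/2}\bar u'(r)^2\,\frac{dr}r\le C+C_u\varepsilon .$$
Let $\varepsilon\to0$. ∎

## 5. Proof of Theorem 1

Adding dummy variables preserves admissibility, by Fubini's theorem. So we may assume $n=6$.

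**Lemma 6.** *There are absolute constants $r_*\in(0,\frac12)$ and $C$ with the following property. If $u$ is admissible in $B_1$ and $\operatorname{osc}_{B_1}u\le1$, then at least one of the following holds:*

*(A) $|\nabla u(0)|\le C$, and $|u(x)-u(0)-\nabla u(0)\cdot x|\le C|x|^{3/2}$ in $B_1$;*

*(B) $\operatorname{osc}_{B_s}u\le s/2$ for some $s\in[r_*,\frac12]$.*

*Proof.* Let $\Lambda=\max_{\overline B_{1/2}}u$, attained at $z$. Let $\delta>0$ be a small absolute constant, fixed in Case 2.

**Case 1: $u(0)\le\Lambda-\delta$.** By (1.3) and covering, $[u]_{C^{\alpha_0}(B_{3/4})}\le C$. So there is $d=d(\delta)\in(0,\frac14)$ such that
$$u\le\Lambda-\delta/2\ \text{ in }B_d,\qquad u\ge\Lambda-\delta/2\ \text{ in }B_d(z).$$
Testing the equation with a cutoff gives $\int_{B_{3/4}}f(u)\le C$. Since $f$ is nondecreasing,
$$0\le-\Delta u\le f(\Lambda-\delta/2)\le\frac1{|B_d|}\int_{B_d(z)}f(u)\le Cd^{-6}\qquad\text{in }B_d.$$
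Interior estimates for the Laplacian give (A) for $|x|\le d/2$. For larger $|x|$, it follows from the bounds on $\operatorname{osc}u$ and $\nabla u(0)$.

**Case 2: $u(0)>\Lambda-\delta$.** Let $y$ maximize $u(x)-|x|^2$ over $\overline B_{1/2}$. Then $|y|^2\le u(y)-u(0)<\delta$. For small $\delta$ it follows that
$$\nabla u(y)=2y,\qquad u(y)>\Lambda-\delta,\qquad B_{1/4}(y)\subset B_{1/2}.$$
Let $\omega(\rho)\ge0$ be the mean of $u(y)-u$ over $\partial B_\rho(y)$. Apply Proposition 5 to $u(y+\cdot/8)-u(y)$. With the one-dimensional Hardy inequality, this gives
$$\int_0^{1/16}\Big(\frac{\omega(\rho)}\rho\Big)^2\frac{d\rho}\rho\le\int_0^{1/16}\omega'(\rho)^2\,\frac{d\rho}\rho\le C .$$
Hence, for each $\rho_0\in(0,\frac1{16})$, there is $\rho\in[\rho_0,\frac1{16}]$ with $\omega(\rho)\le C\rho\,|\log(16\rho_0)|^{-1/2}$.

The function $\Lambda-u$ is nonnegative and subharmonic in $B_\rho(y)$, and its mean over $\partial B_\rho(y)$ is at most $\delta+\omega(\rho)$. Therefore
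$$\operatorname*{osc}_{B_{\rho/2}(y)}u\le\sup_{B_{\rho/2}(y)}(\Lambda-u)\le C_1\delta+C_1\rho\,|\log(16\rho_0)|^{-1/2},$$
with $C_1$ absolute. First fix $\rho_0$ so that the last term is at most $\rho/16$. Then fix $\delta$ so that $C_1\delta\le\rho_0/16$ and $\sqrt\delta\le\rho_0/4$. Now $B_{\rho/4}\subset B_{\rho/2}(y)$, so (B) holds with $s=\rho/4$ and $r_*=\rho_0/4$. ∎

**The gradient estimate.** Fix $\alpha\in(0,\frac12]$ with $r_*^\alpha\ge\frac12$. Then (B) implies $\operatorname{osc}_{B_s}u\le s^{1+\alpha}$, so the lemma applies again to $s^{-1-\alpha}u(s\,\cdot)$.

Start with $\operatorname{osc}_{B_1}u\le1$ and iterate as long as (B) holds. We obtain radii $1=R_0>R_1>\cdots$ with
$$r_*\le R_{k+1}/R_k\le\tfrac12,\qquad\operatorname{osc}_{B_{R_k}}u\le R_k^{1+\alpha}.$$
We claim that
$$|\nabla u(0)|\le C,\qquad|u(x)-u(0)-\nabla u(0)\cdot x|\le C|x|^{1+\alpha}\quad\text{in }B_1.\tag{5.1}$$
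If the iteration never stops, then $|u(x)-u(0)|\le C|x|^{1+\alpha}$ and $\nabla u(0)=0$, so (5.1) holds.

If it stops at $R_k$, then (A) holds for $R_k^{-1-\alpha}u(R_k\,\cdot)$. This gives $|\nabla u(0)|\le CR_k^\alpha$, and it gives (5.1) for $|x|<R_k$. For $|x|\ge R_k$, both $|u(x)-u(0)|$ and $|\nabla u(0)\cdot x|$ are at most $C|x|^{1+\alpha}$. This proves the claim.

Now let $u$ be as in Theorem 1, normalized by $\|u\|_{L^1(B_1)}=1$. By (1.3) and covering, $|u|\le C$ in $B_{7/8}$. Applying (5.1) in $B_{1/8}(x_0)$ for every $x_0\in\overline B_{3/4}$ gives $\|u\|_{C^{1,\alpha}(\overline B_{3/4})}\le C$.

**The estimates for $F(u)$.** Put $\Phi=F(u)$. The equation gives
$$\partial_j\Phi=\partial_i\mathcal T_{ij},\qquad\mathcal T_{ij}=\tfrac12|\nabla u|^2\delta_{ij}-u_iu_j,$$
and we have just shown that $\|\mathcal T\|_{C^\alpha(B_{3/4})}\le C$.

Let $\Phi_s(x)=\int\Phi(x-sz)\eta(z)\,dz$, where $\eta$ is a standard mollifier, $x\in B_{1/2}$ and $0<s\le\frac14$. By the identity above, both $\nabla\Phi_s$ and $\partial_s\Phi_s$ are sums of terms
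$$s^{-1}\int\mathcal T_{ij}(x-sz)\,k(z)\,dz,$$
with fixed kernels $k\in C_c^\infty(B_1)$ of integral zero. Hence $|\nabla\Phi_s|+|\partial_s\Phi_s|\le Cs^{\alpha-1}$, and so $|\Phi-\Phi_s|\le Cs^\alpha$. Taking $s=|x-y|/4$ gives $|\Phi(x)-\Phi(y)|\le C|x-y|^\alpha$. This completes the proof of (1.1).

For (1.2), let $t_0=\min_{\overline B_{1/2}}u$. Then $0\le t_0\le C$ and $f(t_0)\le C\int_{B_{1/2}}f(u)\le C$. So $F(t_0)\le t_0f(t_0)\le C$, and (1.2) follows from (1.1). ∎

## 6. Proof of Theorem 2

In this section, constants may depend on $\Omega$. We have $u\ge0$ by the maximum principle, and we normalize $\|u\|_{L^1(\Omega)}=1$.

### Part (i)

For convex $f$ this is [5, Theorem 1.1], so assume that $\Omega$ is $C^3$. Linear theory gives $u\in W^{3,q}(\Omega)$ for all $q<\infty$, and in particular $u\in C^2(\overline\Omega)$.

By stability, the first Dirichlet eigenfunction of $-\Delta-f'(u)$ is a positive supersolution. After flattening the boundary, the energy estimates of [3, 4] quoted in Section 1 therefore give
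$$\|\nabla u\|_{L^2(\Omega)}\le C.\tag{6.1}$$

The rest of the argument is local, so by adding variables we may assume $3\le n\le9$. Put $N=(n-2)/2$, so that $0<N<4$.

Fix a boundary point and take it as the origin. Near it, write $\Omega=\{x_n>\varphi(x')\}$ with $\varphi(0)=0$ and $\nabla\varphi(0)=0$. In the spirit of [3], we use the approximate dilation field
$$\tilde x=x+\big(x'\cdot\nabla\varphi(x')-\varphi(x')\big)e_n .$$
It is tangent to $\partial\Omega$ and satisfies $|\nabla^k(\tilde x-x)|\le Cr^{2-k}$ for $k=0,1,2$.

For small $\rho$, set
$$I(\rho)=\int_{\Omega\cap B_\rho}r^{2-n}|\nabla u|^2,\qquad J=\int_{\Omega\cap B_\rho}r^{2-n}u_r^2,\qquad A=I(2\rho)-I(\rho).$$
Let $g=|\nabla u|+|u|/r$. The zero extension of $u$ vanishes on a cap of fixed aperture in every small sphere $\partial B_s$. So Poincaré's inequality on spheres gives
$$\int_{\Omega\cap\partial B_s}g^2\le C\int_{\Omega\cap\partial B_s}|\nabla u|^2.\tag{6.2}$$

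Let $\chi$ be a cutoff supported in $\{\varepsilon<r<2\rho\}$, equal to $1$ on $\{2\varepsilon\le r\le\rho\}$, with $|\nabla^k\chi|\le Cr^{-k}$ for $k\le2$. Put
$$Z=\chi r^{-N}\tilde x,\qquad\zeta=Z\cdot\nabla u,\qquad\psi=\chi r^{-N}u .$$
Both $\zeta$ and $\psi$ belong to $H_0^1(\Omega)$. On this space, the form
$$Q(\xi_1,\xi_2)=\int_\Omega\big(\nabla\xi_1\cdot\nabla\xi_2-f'(u)\xi_1\xi_2\big)$$
is nonnegative by stability. Also, $\Delta\zeta+f'(u)\zeta=L_Zu$.

We now estimate three values of $Q$. Where $\nabla\chi\ne0$, each integrand below is $O(r^{2-n}g^2)$. By (6.2), these regions contribute at most $CA+o(1)$ as $\varepsilon\to0$.

First, direct substitution gives
$$q_{r^{-N}x}(\xi)=N(4-N)\,r^{2-n}(\theta\cdot\xi)^2,$$
which is the computation underlying [3, Lemma 2.1]. By (2.2),
$$Q(\zeta,\zeta)=-\int_\Omega q_Z(\nabla u)\le-N(4-N)J+C\rho I(\rho)+CA+o(1).$$

Second, by (2.1),
$$Q(\zeta,\psi)=\int_\Omega\big(2\partial_iZ_j\,u_j\psi_i+\psi\,\Delta Z\cdot\nabla u\big).$$
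We have $\nabla(r^{-N}x)=r^{-N}(\mathrm{Id}-N\theta\otimes\theta)$, and $\Delta(r^{-N}x)$ is a multiple of $r^{-N-1}\theta$. So, where $\chi=1$, the integrand equals
$$r^{2-n}\big(2|\nabla u|^2+O(|u_r|g)+O(rg^2)\big).$$
Young's inequality and (6.2) give, for small $\rho$,
$$Q(\zeta,\psi)\ge I(\rho)-CJ-CA-o(1).$$

Third, since $f'\ge0$,
$$Q(\psi,\psi)\le\int_\Omega|\nabla\psi|^2\le CI(\rho)+CA .$$

Insert these three bounds in $Q(\zeta-t\psi,\zeta-t\psi)\ge0$, with $0<t<1$, and let $\varepsilon\to0$. We obtain
$$\big(N(4-N)-Ct\big)J+\big(2t-Ct^2-C\rho\big)I(\rho)\le CA .$$
Fix $t$ small, and then $\rho_1$ small. It follows that
$$I(\rho)\le C\big(I(2\rho)-I(\rho)\big)\qquad\text{for all }\rho\le\rho_1 .$$
By (6.1), this gives $I(\rho_1)\le C$. Hole-filling then gives $I(\rho)\le C\rho^{2\gamma}$ for some $\gamma\in(0,\alpha_0]$, uniformly over boundary points.

Let $x\in\Omega$ with $d=\operatorname{dist}(x,\partial\Omega)\le\rho_1/2$. By (6.2) and the decay of $I$ at the nearest boundary point, the mean of $u$ over $B_d(x)$ is at most $Cd^\gamma$. Rescaling (1.3), we get
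$$u(x)\le Cd^\gamma,\qquad[u]_{C^\gamma(B_{d/2}(x))}\le C.$$
These two bounds, together with (1.3) away from the boundary, prove (i).

### Part (ii)

Let $\Lambda=\max u$, attained at $z$. The normalization gives $\Lambda\ge1/|\Omega|$. By (i), there is $d=d(\Omega)>0$ such that
$$u\le\Lambda/2\ \text{ in }\{\operatorname{dist}(\cdot,\partial\Omega)<3d\},\qquad u\ge\Lambda/2\ \text{ in }B_d(z).$$
In particular, $B_{3d}(z)\subset\Omega$. Testing the equation with a cutoff gives
$$f(\Lambda/2)\le C\int_{B_d(z)}f(u)\le C.$$
Hence $|\Delta u|\le C$ within distance $3d$ of $\partial\Omega$. The boundary $W^{2,q}$ estimates, which hold in $C^{1,1}$ domains, bound $u$ in $C^{1,1/2}$ within distance $2d$ of $\partial\Omega$. Theorem 1 covers the rest of $\Omega$. Finally, (1.2) applied in $B_d(z)$ gives $F(\Lambda)\le C$. ∎

## 7. The MEMS problem and sharpness

*Proof of Corollary 3.* (a) Fix $\lambda<\lambda^*$. Extend $f$ from $[0,\max u_\lambda]$ to $\mathbb R$, affinely to the right and by $f(0)e^{tf'(0)/f(0)}$ for $t<0$. The extension is $C^1$, positive and nondecreasing, and it is convex if $f$ is. Theorem 2(ii), applied to the nonlinearity $\lambda f$, gives
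$$\|u_\lambda\|_{C^{1,\alpha}(\overline\Omega)}\le C|\Omega|,\qquad\lambda F(\max u_\lambda)\le C|\Omega|^2 .$$
Let $\lambda\uparrow\lambda^*$. Since $F(t)\to\infty$ as $t\uparrow1$, we get $\max u^*<1$. Linear theory then shows that $u^*$ is classical.

(b) By Theorem 1, $u\in C^{1,\alpha}_{\rm loc}$. Suppose that $u(z)=1$. Then $\nabla u(z)=0$, so there is $K>0$ with $0\le1-u\le Ks^{1+\alpha}$ in $B_{2s}(z)$ for all small $s$. Testing the equation with a cutoff gives
$$f(1-Ks^{1+\alpha})\le\frac1{|B_s|}\int_{B_s(z)}f(u)\le CKs^{\alpha-1}.$$
Thus $f(t)=O\big((1-t)^{-(1-\alpha)/(1+\alpha)}\big)$ as $t\uparrow1$. This contradicts $\int_0^1f=\infty$. ∎

**Sharpness of the dimension in Theorem 1.** Let $n\ge7$. Since $n-1<(n-2)^2/4$, there is $\beta\in(0,1)$ with
$$(2-\beta)(n+\beta-2)\le(n-2)^2/4 .$$
The smooth function $u_\varepsilon=-(\varepsilon^2+r^2)^{\beta/2}$ solves $-\Delta u_\varepsilon=f_\varepsilon(u_\varepsilon)$, where
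$$f_\varepsilon(t)=\beta(n+\beta-2)|t|^{1-2/\beta}+\beta(2-\beta)\varepsilon^2|t|^{1-4/\beta}\qquad(t<0).$$
This nonlinearity is positive, increasing and convex.

Put $k=\varepsilon^2/(\varepsilon^2+r^2)$. Since $4-\beta\le n+\beta-2$,
$$r^2f_\varepsilon'(u_\varepsilon)=(2-\beta)(1-k)\big[n+\beta-2+(4-\beta)k\big]\le(2-\beta)(n+\beta-2).$$
By Hardy's inequality, $u_\varepsilon$ is stable. As $\varepsilon\to0$, the functions $u_\varepsilon$ stay bounded in $B_1$, while $\|\nabla u_\varepsilon\|_{L^\infty(B_{1/2})}\ge c\,\varepsilon^{\beta-1}\to\infty$. So no universal Lipschitz estimate holds for $n\ge7$.
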